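\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\P{{\bf P}}
\def\gp{{\Gamma}}
\def\eps{\varepsilon}
\def\wsf{\mathsf{WSF}}
\def\fsf{\mathsf{FSF}}
\def\dfnterm#1{\textit{\textbf{#1}}}

\begin{document}

\title[Elementary Invariant Couplings]{Invariant Coupling of Determinantal Measures \\ by Elementary Means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_1 \le Q_2$ be positive contractions on $\ell^2(W)$ that commute with
a group $\gp$ of permutations of a countable set $W$. Lyons and Thom proved
that the determinantal measures $\P^{Q_1}$ and $\P^{Q_2}$ have a
$\gp$-invariant sofic monotone coupling when $\gp$ is a finitely generated
sofic group and $W$ is the vertex set or the edge set of its Cayley diagram.
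We give a short proof of their theorem, in which a change of variable and
the resolvent identity take the place of von Neumann algebras and
ultraproducts. A second elementary argument, which uses no finite
approximations, shows that an invariant monotone coupling exists for every
$\gp$ and $W$. In particular, the wired and free uniform spanning forests of
any connected locally finite graph have an automorphism-invariant monotone
coupling.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s.intro}

When one invariant percolation on a group stochastically dominates another,
it is useful to realize the two on one probability space, the smaller inside
the larger, with a joint law that is again invariant. On an amenable group,
this is achieved by averaging. Mester \cite{Mester} showed that in general
it cannot be achieved at all, so that any positive result must use something
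about the measures involved. For the wired and free uniform spanning forests,
$\wsf$ and $\fsf$, Bowen \cite{Bowen} found such a coupling on residually
amenable groups. Lyons and Thom \cite[Theorem 5.1]{LT} then treated all
finitely generated sofic groups and all pairs of determinantal measures
$\P^{Q_1}$, $\P^{Q_2}$, on vertices or on edges, whose kernels are
equivariant and satisfy $0 \le Q_1 \le Q_2 \le I$. Their coupling is itself
sofic, that is, a limit of couplings on finite graphs.

Our main purpose is to give a short proof of this theorem. We keep the idea
of Lyons and Thom of coupling on finite graphs and passing to a limit. The
difficulty is to copy $Q_1$ and $Q_2$ to a finite graph without destroying
the inequalities $0 \le Q_1 \le Q_2 \le I$. In \cite[Section 4]{LT}, this is
done by embedding the group von Neumann algebra in a tracial ultraproduct,
showing that the embedding respects matrix entries, factoring one operator
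through the other, and lifting the factors. Lyons and Thom remark that the
ultraproducts could be avoided. We dispense with the embedding, the
factorization and the lifting as well. The observation is that the pair
$(Q_1, Q_2)$ is an explicit function of a single self-adjoint operator $T$,
and that this function yields an ordered pair of positive contractions for
\emph{every} self-adjoint $T$, whatever its norm. Thus we may simply truncate
the matrix of $T$ and copy it to the finite graph. The resolvent identity
shows that the resulting pairs converge.

The same observation leads to a second proof that an invariant monotone
coupling exists, valid for every group of permutations of every countable
set. Truncating $T$ reduces the problem to kernels of finite range with
spectrum in $(0, 1)$. For these, we pass from $Q_1$ to $Q_2$ in finitely many
rounds, each of which adds rank-one operators supported on finite blocks that
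are far apart. The blocks are nearly independent given the configuration
outside them. A random ordering lets us make them exactly independent at
small cost, after which they can be coupled one by one. We have not found
this generalization in the literature. It includes the non-unimodular
transitive graphs left aside in \cite[Section 8]{LT}, as well as non-sofic
groups, examples of which have now been announced (see, e.g., \cite{BJ}).

Among related results, Ray and Spinka \cite{RaySpinka} obtained invariant
monotone couplings for several classes of processes under conditions of
Holley type. A recent preprint \cite{OpenAI} shows that each invariant
determinantal measure on a countable group is a factor of a Bernoulli shift;
this concerns one measure at a time. We use neither result.

Section \ref{s.def} recalls what we need about determinantal measures.
Section \ref{s.pairs} contains the change of variable, and Section
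\ref{s.sofic} completes the proof of the theorem of Lyons and Thom. The
reader who wants only that theorem may stop there. The tools for arbitrary
groups are in Section \ref{s.sparse} and are applied in Section
\ref{s.general}.

\section{Determinantal probability measures}\label{s.def}

Let $W$ be finite or countable. For an operator $Q$ on $\ell^2(W)$, write
$Q_{AB}$ for the submatrix with rows in $A$ and columns in $B$. If
$0 \le Q \le I$, then the \dfnterm{determinantal measure} $\P^Q$ is the
unique law of a random set $X \subseteq W$ such that
$$
\P[F \subseteq X] = \det Q_{FF}
$$
for all finite $F \subseteq W$; see \cite{Lyons}. Writing $I_A$ for the
diagonal matrix that is $1$ on $A$ and $0$ elsewhere, we get by
inclusion-exclusion that
\begin{equation}\label{e.cyl}
\P[X \cap F = \sigma] = \big|\det (Q_{FF} - I_{F \setminus \sigma})\big|
\qquad (\sigma \subseteq F)\,.
\end{equation}
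In particular, entrywise convergence of kernels implies weak convergence of
the measures.

A coupling $(X, Y)$ of two laws on $2^W$ is \dfnterm{monotone} if
$X \subseteq Y$ a.s. Like \cite{LT}, we start from the following fact about
finite matrices, in which no group appears. It is the domination theorem of
\cite{Lyons, BBL} combined with Strassen's theorem \cite{Strassen}.

\begin{thm}\label{t.finite}
If\/ $W$ is finite and $0 \le Q_1 \le Q_2 \le I$ on $\ell^2(W)$, then
$\P^{Q_1}$ and $\P^{Q_2}$ have a monotone coupling.
\end{thm}

When a group $\gp$ acts on $W$, an operator is \dfnterm{equivariant} if it
commutes with the action. The laws on $2^W \times 2^W$ form a weakly compact
set, in which both monotonicity and $\gp$-invariance are closed conditions.

\section{Ordered pairs of positive contractions}\label{s.pairs}

The function
$$
f(t) := \frac{2t}{1 + t^2} = \frac1{t - i} + \frac1{t + i}
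$$
maps $\mathbb R$ into $[-1, 1]$ and restricts to a homeomorphism of
$[-1, 1]$. Given a bounded self-adjoint operator $T$ on $\ell^2(W)^3$, write
$f(T)$ as a $3 \times 3$ matrix of operators on $\ell^2(W)$, and define
\begin{equation}\label{e.Phi}
\Phi_1(T) := a^* a\,, \qquad \Phi_2(T) := a^* a + b^* b\,,
\qquad \text{where } f(T) =
\begin{pmatrix} * & * & * \\ a & * & * \\ b & * & * \end{pmatrix}.
\end{equation}
The use of $f$ to remove a norm constraint comes from the proof of
Kaplansky's density theorem \cite{Kaplansky}, and the proof of (iii) below is
the standard argument for strong resolvent convergence
\cite[Theorem VIII.25]{ReedSimon}. In (iii), vectors and operators are
extended by zero to the union of the index sets; this is compatible with
\eqref{e.Phi} because $f(0) = 0$.

\begin{lem}\label{l.pairs}
The maps $\Phi_1$ and $\Phi_2$ have the following properties.
\begin{enumerate}
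\item[(i)] For every bounded self-adjoint $T$, we have
$0 \le \Phi_1(T) \le \Phi_2(T) \le I$.
\item[(ii)] If\/ $0 \le Q_1 \le Q_2 \le I$ are equivariant, then there is an
equivariant self-adjoint contraction $T$ with $\Phi_j(T) = Q_j$ for
$j = 1, 2$.
\item[(iii)] Let $T_n$ and $T$ be bounded self-adjoint operators on
$\ell^2(W_n)^3$ and $\ell^2(W)^3$, where each point of\/ $W$ lies in $W_n$
for all large $n$. If $\|T_n u - T u\| \to 0$ for every finitely supported
$u \in \ell^2(W)^3$, then $\Phi_j(T_n) \to \Phi_j(T)$ entrywise on $W$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $\|f(T)\| \le 1$, we have $\|a u\|^2 + \|b u\|^2 \le \|u\|^2$ for
all $u \in \ell^2(W)$.

(ii) Put $a := Q_1^{1/2}$ and $b := (Q_2 - Q_1)^{1/2}$. The map
$u \mapsto (a u, b u)$ is a contraction because $a^2 + b^2 = Q_2$. Hence so
is the self-adjoint operator
$$
H := \begin{pmatrix} 0 & a & b \\ a & 0 & 0 \\ b & 0 & 0 \end{pmatrix}.
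$$
Take $T := g(H)$, where $g$ is the inverse of $f$ on $[-1, 1]$. Then
$f(T) = H$. Continuous functions of equivariant self-adjoint operators are
equivariant, so $T$ is equivariant.

(iii) Let $z = \pm i$. If $u$ is finitely supported and $w = (T - z) u$, then
$$
(T_n - z)^{-1} w - (T - z)^{-1} w = (T_n - z)^{-1} (T - T_n) u \to 0\,,
$$
since all these resolvents have norm at most $1$. Such $w$ are dense in
$\ell^2(W)^3$, so the left-hand side tends to $0$ for every
$w \in \ell^2(W)^3$. Summing over $z = \pm i$ gives $f(T_n) w \to f(T) w$.
The entries of $a^* a$ and $b^* b$ are inner products of columns of $a$ and
of $b$, so they converge too.
\end{proof}

\section{Existence of sofic monotone couplings}\label{s.sofic}

Let $\gp$ be generated by a finite symmetric set $S$, with word length
$|\cdot|$. Its \dfnterm{Cayley diagram} $G$ has an edge labelled $s$ from
$\gamma$ to $\gamma s$ for each $(\gamma, s) \in \gp \times S$. Thus both the
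vertex set and the edge set have the form $W = \gp \times D$, where $D$ is a
point or $S$, and $\gp$ acts by left multiplication. The equivariant
operators in these two cases are the elements of the algebras called $R(\gp)$
and $R(\gp, S)$ in \cite{LT}.

Call a vertex $v$ of a finite $S$-labelled directed graph \dfnterm{$r$-good}
if its ball of radius $r$ is isomorphic, as a rooted labelled graph, to the
ball of radius $r$ about the identity in $G$. The isomorphism is then unique,
and we write $v \gamma$ for the vertex that corresponds to $\gamma$. The
group is \dfnterm{sofic} if there are finite graphs $G_n$, with vertex sets
$V_n$, in which the proportion of $r$-good vertices tends to $1$ for each $r$.

A pair of subsets of $V_n \times D$, seen from an $r$-good vertex $v$ through
the map $\gamma \mapsto v \gamma$, is a pair of subsets of
$\{|\gamma| \le r\} \times D$. A law on $2^W \times 2^W$ is \dfnterm{sofic}
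if for some such sequence $(G_n)_n$, it is the limit, on every ball, of
random pairs of subsets of $V_n \times D$ seen from an independent uniform
vertex. (One can make the pairs deterministic by taking disjoint unions of
many samples.) A sofic law is $\gp$-invariant. Indeed, for $s \in S$, the map
$v \mapsto v s$ is injective on the $2$-good vertices, so it changes the
uniform distribution by $o(1)$ in total variation, while it translates the
view by $s^{-1}$.

\begin{thm}[Lyons--Thom]\label{t.sofic}
Let $\gp$ be a finitely generated sofic group, and let $W$ be the vertex set
or the edge set of a Cayley diagram of\/ $\gp$. If\/
$0 \le Q_1 \le Q_2 \le I$ are equivariant operators on $\ell^2(W)$, then
$\P^{Q_1}$ and $\P^{Q_2}$ have a monotone coupling that is sofic, and hence
$\gp$-invariant.
\end{thm}

\begin{proof}
Take $T$ from Lemma \ref{l.pairs}(ii), and regard it as a $\gp \times \gp$
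matrix whose entries are square matrices of size $3|D|$. Then
$T(\gamma, \gamma') = t(\gamma^{-1} \gamma')$ for a function $t$ with
$t(\gamma^{-1}) = t(\gamma)^*$. Let $r_n \to \infty$ so slowly that the
proportion of $3 r_n$-good vertices of $G_n$ tends to $1$. For
$u, v \in V_n$, put
$$
T_n(u, v) :=
\begin{cases}
t(\gamma) & \text{if $u$ and $v$ are $r_n$-good and $v = u \gamma$ with
$|\gamma| \le r_n$,} \\
0 & \text{otherwise.}
\end{cases}
$$
In the first case, $u = v \gamma^{-1}$, so $T_n$ is a self-adjoint operator
on $\ell^2(V_n \times D)^3$. By Lemma \ref{l.pairs}(i) and Theorem
\ref{t.finite}, there is a monotone coupling $\mu_n$ of $\P^{\Phi_1(T_n)}$
and $\P^{\Phi_2(T_n)}$. By compactness, a subsequence of the $\mu_n$, seen
from a uniform vertex, converges to a law $\mu$. This law is monotone and
sofic.

It remains to identify the marginals of $\mu$. Let $v_n \in V_n$ be any
$3 r_n$-good vertices, and identify $v_n \gamma$ with $\gamma$ for
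$|\gamma| \le 3 r_n$. Every vertex within distance $2 r_n$ of $v_n$ is
$r_n$-good. Hence for $|\gamma| \le r_n$, column $\gamma$ of $T_n$ is column
$\gamma$ of $T$ with the entries at distance greater than $r_n$ from $\gamma$
set to $0$. The columns of $T$ are square summable, so Lemma
\ref{l.pairs}(iii) gives $\Phi_j(T_n) \to Q_j$ entrywise. That is,
$\P^{\Phi_j(T_n)}$ seen from $v_n$ converges to $\P^{Q_j}$. Since the $v_n$
were arbitrary, the probability of each cylinder event converges uniformly
over the $3 r_n$-good vertices. Averaging over the vertices shows that the
marginals of $\mu$ are $\P^{Q_1}$ and $\P^{Q_2}$.
\end{proof}

\section{Sparse operators and their determinantal measures}\label{s.sparse}

From now on, $\gp$ is any group of permutations of a countable set $W$.
Nothing from Section \ref{s.sofic} will be used. Call a bounded operator
\dfnterm{sparse} if the number of non-zero entries in its rows and columns is
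bounded. Sums, products and adjoints of sparse operators are sparse. The next
lemma is a version for pairs of the approximation by group-ring elements in
\cite[Section 7]{LT}.

\begin{lem}\label{l.sparse}
Every equivariant pair $0 \le Q_1 \le Q_2 \le I$ is an entrywise limit of
pairs $(K, K + b^* b)$, where $K$ and $b$ are sparse and equivariant and,
for some $\eps \in (0, 1/2)$ depending on the pair,
\begin{equation}\label{e.gap}
\eps I \le K \le K + b^* b \le (1 - \eps) I\,.
\end{equation}
\end{lem}

\begin{proof}
Take $T$ from Lemma \ref{l.pairs}(ii), and obtain $T_n$ by setting to $0$ all
entries of modulus less than $1/n$. Since $\|T\| \le 1$, at most $n^2$
entries survive in each row and column. Thus $T_n$ is bounded, sparse,
equivariant and self-adjoint, and Lemma \ref{l.pairs}(iii) gives
$\Phi_j(T_n) \to Q_j$ entrywise. Choose a real polynomial $p_n$ with
$|p_n| \le 1$ and $|p_n - f| \le 1/n$ on the spectrum of $T_n$. The blocks
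$a_n$ and $b_n$ of $p_n(T_n)$ in the positions shown in \eqref{e.Phi} are
sparse and equivariant, are within $1/n$ in norm of those of $f(T_n)$, and
satisfy $a_n^* a_n + b_n^* b_n \le I$. For $n \ge 3$, take $\eps := 1/n$,
$K := \eps I + (1 - 2\eps) a_n^* a_n$ and $b := (1 - 2\eps)^{1/2} b_n$.
\end{proof}

Fix such $K$, $b$ and $\eps$ for the rest of this section. For $x \in W$ and
$C \subseteq W$, put
$$
v_x := b^* \delta_x\,, \qquad
B_x := \{x\} \cup \operatorname{supp} v_x\,, \qquad
K^C := K + b^* I_C\, b = K + \sum_{x \in C} v_x v_x^*\,.
$$
We call $B_x$ the \dfnterm{block} of $x$. Join distinct points $x, y \in W$
by an edge if $K(x, y) \ne 0$ or if some block contains both. This graph is
$\gp$-invariant, and its degrees are bounded by some $d$. Each block has at
most $d + 1$ points, and each point lies in at most $d + 1$ blocks. Every
$K^C$ has spectrum in $[\eps, 1 - \eps]$, and $K^C(x, y) = 0$ unless $x$ and
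$y$ are equal or adjacent.

The next lemma says that distant points have little influence on a block. For
earlier results on the Gibbs property of determinantal measures with spectrum
in $(0, 1)$, see Shirai and Takahashi \cite{ST}. Given $R$, let $N_x$ be the
set of points outside $B_x$ that are within distance $R$ of $x$.

\begin{lem}\label{l.local}
For every $\eta > 0$, there is $R \ge 2$ with the following property. Let
$C \subseteq W$, $X \sim \P^{K^C}$, $x \in W$ and
$N_x \subseteq A \subseteq W \setminus B_x$. Then the conditional laws of
$X \cap B_x$ given $X \cap A$ and given $X \cap N_x$ a.s.\ differ by at most
$\eta$ in total variation.
\end{lem}

\begin{proof}
By martingale convergence, we may assume that $A$ is finite. Write
$L := K^C$ and $B := B_x$. For $\alpha \subseteq A$, put
$M := L_{AA} - I_{A \setminus \alpha}$. Then $2M = J - E$, where
$J := I_\alpha - I_{A \setminus \alpha}$ is a diagonal matrix of signs and
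$E := I - 2 L_{AA}$ has norm at most $1 - 2\eps$. Hence $M$ is invertible,
with $M^{-1} = 2 \sum_{k \ge 0} (J E)^k J$. By \eqref{e.cyl} and Schur's
determinant formula,
$$
\P[X \cap B = \beta \mid X \cap A = \alpha]
= \Big|\det\Big(L_{BB} - I_{B \setminus \beta}
- 2 \sum_{k \ge 0} L_{BA} (J E)^k J L_{AB}\Big)\Big|\,.
$$
The $k$th term of the series involves only points within distance $k + 2$ of
$x$. So for $k \le R - 2$, it is unchanged when $(A, \alpha)$ is replaced by
$(N_x, \alpha \cap N_x)$. The remaining terms contribute a matrix of norm at
most $(1 - 2\eps)^{R - 1}/\eps$, which tends to $0$ as $R \to \infty$. The
lemma follows because the determinant is uniformly continuous on matrices of
size at most $d + 1$ and norm at most $1 + 1/\eps$.
\end{proof}

We can now add infinitely many of the operators $v_x v_x^*$ at once. The
proof corrects each block in turn, conditionally on its past, as in the
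couplings of Ornstein \cite{Ornstein} and Marton \cite{Marton}. Since the
corrections are made to a sample that already exists, there is no need for a
first block.

\begin{lem}\label{l.round}
Let $\eta$ and $R$ be as in Lemma \ref{l.local}. Let $C$ and $\Lambda$ be
disjoint subsets of\/ $W$, where $\Lambda$ has a linear order $<$ and its
points are at mutual distance greater than $R + 1$. Then there is a coupling
$(X, Y)$ of\/ $\P^{K^C}$ and $\P^{K^{C \cup \Lambda}}$ such that $X$ and $Y$
agree on $Z := W \setminus \bigcup_{x \in \Lambda} B_x$ and
$$
\P[X \cap B_x \not\subseteq Y] \le 2\eta \qquad (x \in \Lambda)\,.
$$
Its law is a measurable $\gp$-equivariant function of $(C, \Lambda, <)$.
\end{lem}

\begin{proof}
The blocks $B_x$ for $x \in \Lambda$ are disjoint, and $N_x \subseteq Z$. Let
$X \sim \P^{K^C}$ and $Y \sim \P^{K^{C \cup \Lambda}}$. The two kernels agree
on $Z \times Z$, so $X \cap Z$ and $Y \cap Z$ have the same law. For
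$\omega \subseteq Z$, let $p_x^\omega$ be the law of $X \cap B_x$ given
$X \cap N_x = \omega \cap N_x$, and define $q_x^\omega$ from $Y$ in the same
way.

We first make the blocks conditionally independent. Write $\omega := X \cap Z$
and $A_x := Z \cup \bigcup_{y < x} B_y$, and let $r_x$ be the conditional law
of $X \cap B_x$ given $X \cap A_x$. Form $X'$ from $X$ as follows, using
independent auxiliary randomness for each $x \in \Lambda$. If
$X \cap B_x = \sigma$, keep $\sigma$ with probability
$\min\{1, p_x^\omega(\sigma)/r_x(\sigma)\}$, and otherwise replace it by a
sample from the normalization of $(p_x^\omega - r_x)^+$. This is the usual
maximal coupling of $r_x$ with $p_x^\omega$, so by Lemma \ref{l.local}, each
block is altered with probability at most $\eta$.

Condition on $X \cap A_x$ and on the auxiliary randomness at all $y < x$.
This determines $X' \cap A_x$, while $X \cap B_x$ still has law $r_x$.
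Therefore $X' \cap B_x$ has law $p_x^\omega$ given $X' \cap A_x$. Applying
this to the largest element of a finite subset of $\Lambda$ and using
induction, we see that given $\omega$, the sets $X' \cap B_x$ are independent
with laws $p_x^\omega$. Form $Y'$ from $Y$ in the same way.

Next we couple $X'$ with $Y'$. Theorem \ref{t.finite} gives a monotone
coupling of the restrictions of $X$ and $Y$ to the finite set $B_x \cup N_x$.
On $N_x$, the two coupled sets are nested and have the same law, so they are
equal a.s. Conditioning on their common value yields a monotone coupling of
$p_x^\omega$ and $q_x^\omega$. Such couplings form a compact convex set; let
$\pi_x^\omega$ be its unique element of least Euclidean norm. Sampling one
$\omega$ and then using $\pi_x^\omega$ independently in each block gives a
coupling in which $X' \subseteq Y'$ and $X' \cap Z = Y' \cap Z$.

Finally, given $(X', Y')$, sample $X$ from its conditional law given $X'$
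and, independently, $Y$ from its conditional law given $Y'$. Then $X$ and $Y$
agree on $Z$, and $X \cap B_x \subseteq Y$ unless $X$ differs from $X'$ or
$Y$ differs from $Y'$ in $B_x$. This gives the bound $2\eta$. Each joint law
in the construction is uniquely determined by $K$, $b$, $R$ and
$(C, \Lambda, <)$, which gives equivariance. Measurability holds because all
the conditional laws used are limits of conditional laws given finitely many
coordinates.
\end{proof}

\section{Existence of invariant monotone couplings for all groups}
\label{s.general}

It remains to divide $W$ invariantly into finitely many ordered sets to which
Lemma \ref{l.round} applies. We use independent uniform labels. The use of
such labels to supply an invariant notion of the past goes back to Kieffer
\cite{Kieffer}; M\'esz\'aros \cite{Meszaros} applied it to the entropy of
determinantal measures.

\begin{thm}\label{t.general}
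Let $\gp$ be any group of permutations of a countable set $W$. If\/
$0 \le Q_1 \le Q_2 \le I$ are equivariant operators on $\ell^2(W)$, then
$\P^{Q_1}$ and $\P^{Q_2}$ have a $\gp$-invariant monotone coupling.
\end{thm}

\begin{proof}
By Lemma \ref{l.sparse} and compactness, we may assume that $Q_1 = K$ and
$Q_2 = K + b^* b$ are as in \eqref{e.gap}. This fixes $d$. Given $\eta > 0$,
take $R$ from Lemma \ref{l.local}, and let $m$ bound the number of points in
a ball of radius $R + 1$.

Let $U = (U_x)_{x \in W}$ be independent uniform $[0, 1]$ labels. Colour $x$
with the least positive integer that is not the colour of any $y$ within
distance $R + 1$ of $x$ having $U_y < U_x$. This recursion is a.s.\ well
defined: the probability that it has depth at least $n$ at a given point is
at most $m^n/n!$. It uses at most $m$ colours. Let $\Lambda_k$ be the set of
points of colour $k$, ordered by their labels, and put
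$C_k := \Lambda_1 \cup \dots \cup \Lambda_k$, so that $C_0 = \varnothing$ and
$C_m = W$.

Given $U$, let $X_0, \dots, X_m$ be the Markov chain in which
$(X_{k-1}, X_k)$ has the law that Lemma \ref{l.round} assigns to $C_{k-1}$
and $\Lambda_k$. Then $X_0 \sim \P^{Q_1}$ and $X_m \sim \P^{Q_2}$. The
conditional law of the chain depends equivariantly on $U$, so the law of
$(X_0, X_m)$ is $\gp$-invariant. If $w \in X_0 \setminus X_m$, then
$w \in X_{k-1} \setminus X_k$ for some $k$. In that case, $w$ lies in a block
$B_x$ such that $x$ has colour $k$ and $X_{k-1} \cap B_x \not\subseteq X_k$.
At most $d + 1$ blocks contain $w$, and each is used in only one round.
Therefore
$$
\P[w \in X_0 \setminus X_m] \le 2 (d + 1) \eta \qquad (w \in W)\,.
$$
Any weak limit point of these couplings as $\eta \to 0$ is invariant and
monotone.
\end{proof}

For spanning forests, this gives the following.

\begin{cor}\label{c.forests}
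On every connected locally finite graph $G$, there is a monotone coupling of
$\wsf_G$ and $\fsf_G$ that is invariant under all automorphisms of $G$.
\end{cor}

\begin{proof}
Let $W$ contain both orientations of every edge. Within the antisymmetric
functions in $\ell^2(W)$, the closed span of the stars is contained in the
orthogonal complement of the cycles. Let $Q_1 \le Q_2$ be the orthogonal
projections of $\ell^2(W)$ onto these two subspaces; both are equivariant.
Let $W_+ \subseteq W$ contain one orientation of each edge. By
\cite[Theorem 7.8]{BLPS}, $\wsf_G$ and $\fsf_G$ are the determinantal
measures with kernels $2 (Q_1)_{W_+ W_+}$ and $2 (Q_2)_{W_+ W_+}$.

Reversing an edge changes the sign of its row and its column of $Q_j$. Hence
under $\P^{Q_j}$, no edge appears with both orientations, and the $2^k$
orientations of any $k$ distinct edges are equally likely to appear. Thus
forgetting orientations maps $\P^{Q_1}$ to $\wsf_G$ and $\P^{Q_2}$ to
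$\fsf_G$. Now apply Theorem \ref{t.general}.
\end{proof}

For Cayley graphs, with invariance under translations, this corollary is due
to Bowen \cite{Bowen} in the residually amenable case and to Lyons and Thom
\cite[Corollary 5.2]{LT} in the sofic case.

\end{document}
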